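# Prescribed Ricci curvature and the Ricci iteration on three-manifolds of positive Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be any metric of positive Ricci curvature on a closed three-manifold. We prove that $\operatorname{Ric}g=cT$ has a solution with $c>0$ and $|\operatorname{Ric}g|^2<R_g^2/2$, and that this solution is unique up to scaling $g$. Consequently, the Ricci iteration exists for all time, starting from a multiple of any such $T$. No symmetry or smallness is assumed. The theorem fails if $T$ only has positive scalar curvature.

## 1. Introduction

The prescribed Ricci curvature problem on a closed manifold, as formulated by Hamilton [H2] and DeTurck [D2], asks for a metric $g$ and a constant $c>0$ with
$$\operatorname{Ric}g=cT, \tag{1.1}$$
where $T$ is a given positive definite tensor. Solving (1.1) is the first obstacle to constructing Rubinstein's *Ricci iteration* $\operatorname{Ric}g_{i+1}=g_i$, a discretization of the Ricci flow [R, PR].

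**Previous results.** Equation (1.1) is locally solvable [D1], but has no global solution when $c$ is large [DK]. In Kähler geometry, the Calabi–Yau theorem gives existence and uniqueness. There the iteration converges, modulo diffeomorphisms, whenever a Kähler–Einstein metric exists [DR].

Outside Kähler geometry, the global existence results known to us are of two kinds (see the survey [BP]).

* *Perturbative results.* Hamilton [H2], DeTurck [D2], Delanoë [De] and Delay solved (1.1) near certain Einstein metrics. Buttsworth and Hallgren [BH] proved existence and convergence of the iteration near Einstein metrics satisfying a spectral condition.
* *Results under symmetry or another special ansatz.* Hamilton [H2] solved (1.1) for left-invariant $T$ on $\mathrm{SU}(2)$. Buttsworth, Pulemotov, Rubinstein and Ziller [BPRZ] proved that the resulting iteration converges. Other homogeneous spaces are treated in [PR, BPRZ].

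**New results.** Throughout, $M$ is a closed connected three-manifold and metrics are smooth. Write $R$ for the scalar curvature of $g$. Call $g$ **admissible** if
$$R>0\qquad\text{and}\qquad H:=R^2-2|\operatorname{Ric}|^2>0 .$$
If $\lambda_i$ are the Ricci eigenvalues and $\kappa_i=R/2-\lambda_i$ are the principal sectional curvatures, then $H=4\sum_{i<j}\kappa_i\kappa_j$. Positive sectional curvature implies admissibility, and admissibility implies positive Ricci curvature.

**Theorem A.** *Let $T$ be a metric of positive Ricci curvature on $M$. There is exactly one pair $(g,c)$, with $g$ an admissible metric of volume one and $c>0$, such that $\operatorname{Ric}g=cT$. It depends continuously on $T$ in the smooth topology, and every isometry of $T$ is an isometry of $g$.*

**Corollary B.** *For every such $T$ there is exactly one sequence $g_0,g_1,g_2,\dots$ such that $g_0$ is a positive multiple of $T$, the metrics $g_i$ with $i\ge1$ are admissible, and $\operatorname{Ric}g_{i+1}=g_i$ for all $i\geq0$.*

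**Proposition C.** *There is a metric $T$ of positive scalar curvature on $S^3$ for which (1.1) has no admissible solution for any $c>0$.*

Thus the Ricci iteration is a well-defined dynamical system on the whole class of metrics in Hamilton's theorem [H1], taken modulo scaling. We do not prove that it converges, and we assert uniqueness only among admissible metrics.

**Method.** As observed in [H2, DK], equation (1.1) makes the identity map $(M,g)\to(M,T)$ harmonic. In dimension three, harmonic homeomorphisms can have vanishing Jacobian [W]. Our main observation is that a minimum principle does hold when the singular values of the differential are the sides of a triangle. It applies to the area and the inradius of that triangle. Related results are the theorem of Lewy and Gleason–Wolff on harmonic gradients [GW] and that of Kalaj–Zhu on harmonic quasiregular maps [KZ].

The triangle condition is exactly admissibility (§2). The same condition makes the linearized equation nondegenerate (§3). Sections 4 and 5 prove compactness of admissible solutions, and §6 applies the continuity method.

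By [H1], $M$ is a spherical space form. In particular it is orientable and $b_1(M)=0$.

## 2. A minimum principle

Let $(X^3,g)$ be admissible, and let $u:X\to(M,T)$ be a local diffeomorphism with $\operatorname{Ric}g=u^*T$. Put $\mathcal B_gS=\operatorname{div}S-\frac12d\operatorname{tr}S$. Then
$$\mathcal B_g(u^*T)=T(\operatorname{tr}\nabla du,\,du(\cdot)),\tag{2.1}$$
so $u$ is harmonic by the Bianchi identity.

At a given point choose orthonormal frames with $du=\operatorname{diag}(\sigma_1,\sigma_2,\sigma_3)$, where $\sigma_i=\sqrt{\lambda_i}$. Let $K_{ij}$ be the sectional curvatures of $T$ in this frame, and $R_T$ its scalar curvature. The components $B_{ijk}=(\nabla_kdu)_{ij}$ are symmetric and trace-free in $j,k$. The Bochner formula gives
$$(\Delta du)_{ii}=\sigma_i\Big(\lambda_i-\sum_{j\ne i}K_{ij}\lambda_j\Big),\qquad
\tfrac12\Delta R=|B|^2+\sum_i\lambda_i^2-\sum_{i\ne j}K_{ij}\lambda_i\lambda_j.\tag{2.2}$$

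Set $N=\sigma_1+\sigma_2+\sigma_3$ and $a_i=N-2\sigma_i$. Heron's identity reads $H=Na_1a_2a_3$, so admissibility says that all $a_i>0$. Define
$$\mu=\frac{H}{N^2}=\frac{a_1a_2a_3}{N},\qquad F=\log\mu,\qquad P=\frac{\lambda_1\lambda_2\lambda_3}{H}.$$
The triangle with sides $\sigma_i$ has inradius $\sqrt\mu/2$ and circumradius $\sqrt P$. We have
$$\mu\le\min_i\lambda_i,\qquad P\ge\tfrac14\max_i\lambda_i,\qquad P\ge R/9.\tag{2.3}$$
These follow respectively from $a_2a_3\le\lambda_1$, from $H\le4\lambda_1\lambda_2$, and from Schur's inequality.

Regard $F$ and $\log H$ as smooth functions of the matrix $du$, and put
$$Q=-\sum_kD^2F(\nabla_kdu,\nabla_kdu),\qquad Q_H=-\sum_kD^2(\log H)(\nabla_kdu,\nabla_kdu).$$

**Lemma 2.1.** *With $\gamma=1/120$,*
$$Q_H\ge0,\qquad Q\ge\gamma|\nabla F|^2,\qquad Q\ge\frac{2a_1}{2N-a_1}(\nabla_1\log N)^2 .$$

*Proof.* The claims are algebraic and invariant under scaling $(du,B)$. So assume $N=1$ at the point, that is, $\sum a_i=1$.

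The Hessian of a symmetric function $f$ of the singular values, in a direction $Y$, is
$$\sum_{i,j} f_{ij}Y_{ii}Y_{jj}+\frac12\sum_{i<j}\Big[\frac{f_i-f_j}{\sigma_i-\sigma_j}(Y_{ij}+Y_{ji})^2+\frac{f_i+f_j}{\sigma_i+\sigma_j}(Y_{ij}-Y_{ji})^2\Big],$$
extended by continuity to repeated singular values. Writing $l$ for the index different from $i,j$, we obtain
$$-D^2F(Y,Y)=\sum_i\frac{(\operatorname{tr}Y-2Y_{ii})^2}{a_i^2}-(\operatorname{tr}Y)^2
+\sum_{i<j}\Big[\frac{2(Y_{ij}+Y_{ji})^2}{a_ia_j}-\Big(\frac2{a_l}-\frac4{1+a_l}\Big)(Y_{ij}-Y_{ji})^2\Big].$$
For $\log H=F+2\log N$, change the sign of $(\operatorname{tr}Y)^2$ and omit the terms $4/(1+a_l)$.

Hence $Q=Q_0+Q_1+Q_2+Q_3$. Here $Q_0$ involves the components of $B$ with three distinct indices, and $Q_i$ involves $B_{ijj}$ and $B_{jij}$ for $j\neq i$.

*The form $Q_0$.* Put $t_l=B_{ijl}+B_{jil}$. Then $B_{ijl}-B_{jil}=t_j-t_i$. Omitting the terms $4/(1+a_l)$ gives
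$$Q_0\ge\frac{2}{a_1a_2a_3}\Big[\sum a_lt_l^2-\sum_{i<j}a_ia_j(t_i-t_j)^2\Big]=\frac{2(\sum a_lt_l)^2}{a_1a_2a_3}.\tag{2.4}$$

*The form $Q_1$.* Put
$$s_j=B_{1jj}+B_{j1j}\ \ (j=2,3),\qquad n_2=B_{313}-B_{133},\qquad n_3=B_{212}-B_{122},$$
$$x_0=n_2+n_3,\qquad x_1=\frac{s_2+s_3}{a_1},\qquad x_j=\frac{n_j-s_j}{a_j}\ \ (j=2,3).$$
Since $B_{111}=-B_{122}-B_{133}$, we have $\nabla_1\log N=x_0=\sum_{i=1}^3 a_ix_i$ and $\nabla_1F=x_1+x_2+x_3-x_0$. Moreover,
$$Q_1=x_1^2+x_2^2+x_3^2-x_0^2+\sum_{j=2,3}\Big(\frac{2s_j^2}{a_1a_j}-\frac{2n_j^2}{a_j}+\frac{4n_j^2}{1+a_j}\Big).$$

Write $a=a_1$, $b=1-a$, $a_2=bp$, $a_3=bq$ and $\tau=pq\le\frac14$. Define
$$\bar x=px_2+qx_3,\qquad \xi=qx_2+px_3,\qquad \eta=(1+a)x_1-a\bar x,\qquad D=x_2-x_3,$$
and define $z$ by $s_2=a(px_1+\tau D+z)$. Then
$$s_3=a(qx_1-\tau D-z),\qquad n_2=px_0+\tau D+az,\qquad n_3=qx_0-\tau D-az.$$
Using $x_0=ax_1+b\bar x$, direct expansion gives
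$$\begin{aligned}
x_2^2+x_3^2&=\bar x^2+\xi^2+2\tau D^2,\\
\sum_{j=2,3}\Big(\frac{2s_j^2}{aa_j}-\frac{2n_j^2}{a_j}\Big)&=2ax_1^2-4ax_1\bar x-2b\bar x^2-2\tau D^2+\frac{2az^2}{\tau},\\
\eta^2&=x_0^2+x_1^2+\bar x^2+2ax_1^2-4ax_1\bar x-2b\bar x^2 .
\end{aligned}$$
So the corresponding block of $Q_H$ equals $\xi^2+\eta^2+2az^2/\tau$. With (2.4) and symmetry, this proves $Q_H\ge0$.

Put $U=n_2-\frac{1+a_2}{2+b}x_0$. The same identities give
$$Q_1=\xi^2+\eta^2+\frac{2az^2}{\tau}+\frac{4(2+b)}{1+b+\tau b^2}U^2-\frac{2b}{2+b}x_0^2 .$$
The relations $\bar x=(1+a)x_0-a\eta$ and $\xi-\bar x=(q-p)D$, together with $(p-q)^2=1-4\tau$, give
$$\tau(\xi+a\eta)+(p-q)(U-az)-\frac{1-\tau b^2}{2+b}x_0=0 .$$
Let $\ell=4/(1+b)$. Subtract $2\ell x_0$ times this relation from $Q_1$, and complete the squares in $\xi,\eta,z,U$. With $\xi'=\xi-\ell\tau x_0$ and $\eta'=\eta-\ell\tau ax_0$, we get $Q_1\ge\xi'^2+\eta'^2+ex_0^2$, where
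$$\begin{aligned}
e&=\frac{2\ell(1-\tau b^2)-2b}{2+b}-\ell^2\Big[\tau^2(1+a^2)+(1-4\tau)\Big(\frac{a\tau}2+\frac{1+b+\tau b^2}{4(2+b)}\Big)\Big]\\
&=\frac{2a}{1+b}+\frac{4\tau b\,[\,6+b-(2+4\tau)b(1+b)\,]}{(2+b)(1+b)^2}\ \ge\ \frac{2a}{2-a}+\frac{\tau b}{3}.
\end{aligned}$$
In particular every $Q_i$ is nonnegative, and the third claim follows.

Finally, $x_1=b\eta+ax_0$ yields
$$\nabla_1F=\xi+(b-a)\eta+2ax_0=\xi'+(b-a)\eta'+\big[2a+\ell\tau b(1+2a)\big]x_0 .$$
Since $\ell(1+2a)\le12$, Cauchy–Schwarz gives $(\nabla_1F)^2\le(2+4a+432\tau b)Q_1\le120\,Q_1$. Summing over the three directions proves the second claim. ∎

From now on, $\mathcal T$ is a set of metrics of positive Ricci curvature on $M$ that is compact in the smooth topology. Constants may depend on $\mathcal T$.

**Proposition 2.2.** *We have*
$$\Delta\log H\le4P(3-R_T).\tag{2.5}$$
*There are $\delta,C>0$ such that, whenever $T\in\mathcal T$,*
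$$\Delta F\le-Q-\delta P+C\mu.\tag{2.6}$$

*Proof.* We have $\sigma_i\,\partial H/\partial\sigma_i=4\lambda_i(R-2\lambda_i)$. Also
$$\sum_i\lambda_i^2(R-2\lambda_i)=RH-6\lambda_1\lambda_2\lambda_3,\qquad
\sum_{i\ne j}K_{ij}\lambda_i\lambda_j(R-2\lambda_i)=R_T\lambda_1\lambda_2\lambda_3 .$$
The chain rule and (2.2) therefore give
$$\Delta\log H=-Q_H+4R-4(6+R_T)P.$$
Now (2.5) follows from Lemma 2.1 and (2.3). In the same way $\Delta F=-Q+E$, where
$$E=4R-4(6+R_T)P-\frac2N\Big[\sum\sigma_i^3-\sum_{i<j}K_{ij}\sigma_i\sigma_j(\sigma_i+\sigma_j)\Big].$$

We show $E\le-\delta P+C\mu$. By homogeneity assume $\max\sigma_i=1$, so that $E\le C-24P$. If the claim fails, there is a sequence of data with $E>-P/n+n\mu$ and $n\to\infty$. Along it $P$ is bounded, $\mu\to0$, and $\liminf E\ge0$.

Hence $\lambda_1\lambda_2\lambda_3=PH\to0$. After reordering, the triangle inequalities force $(\sigma_1,\sigma_2,\sigma_3)\to(0,1,1)$. Since $P\ge\frac14$,
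$$E\le8-(6+R_T)-(2-2K_{23})+o(1)=-2(K_{12}+K_{13})+o(1).$$
But $K_{12}+K_{13}$ is a Ricci curvature of $T$, so it has a positive lower bound. This is a contradiction. ∎

Two consequences will be used repeatedly. First,
$$\Delta\mu^\gamma\le C\mu\cdot\mu^\gamma.\tag{2.7}$$
Second, multiply (2.6) by $\chi^2$ and integrate by parts. For every compactly supported Lipschitz function $\chi$,
$$\int(|\nabla F|^2+P+R)\chi^2\le C\int(|\nabla\chi|^2+\mu\chi^2).\tag{2.8}$$
All these inequalities are invariant under scaling $g$.

## 3. The linearized equation

The next argument was suggested by the twisted Dirac operator estimates of Llarull and Goette–Semmelmann [GS].

**Proposition 3.1.** *If $g$ is an admissible metric on $M$ and $\operatorname{Ric}'_g(k)=0$, then $k$ is a constant multiple of $g$.*

*Proof.* Recall that
$$2\operatorname{Ric}'(k)_{ij}=\nabla_a\nabla_ik_{aj}+\nabla_a\nabla_jk_{ai}-\Delta k_{ij}-\nabla_i\nabla_j\operatorname{tr}k.$$
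Let $\beta=\operatorname{div}k-d\operatorname{tr}k$. Taking the trace gives $\operatorname{div}\beta=0$. Since $b_1(M)=0$, there is a one-form $\omega$ with $\operatorname{curl}\omega=\beta$ and $\operatorname{div}\omega=0$. Put $S_{ij}=\varepsilon_{iab}\nabla_ak_{bj}$. Then $\varepsilon_{lij}S_{ij}=\beta_l$, so $S$ and $\nabla\omega$ have the same antisymmetric part, of squared norm $|\beta|^2/2$.

We write curvature terms in an oriented eigenframe of $\operatorname{Ric}$, with sums taken cyclically. Commuting derivatives gives $\int\nabla_ak_{bj}\nabla_bk_{aj}=\int(|\operatorname{div}k|^2-\mathcal R)$, where
$$\mathcal R=\sum\big[\kappa_1(k_{22}-k_{33})^2+(4\kappa_1+\kappa_2+\kappa_3)k_{23}^2\big].$$
Pair the equation with $k$ and use $\int\langle\beta,d\operatorname{tr}k\rangle=0$. This yields
$$0=\int\big(|S|^2-|\beta|^2+\mathcal R\big).\tag{3.1}$$
Integration by parts also gives
$$\int|\nabla\omega|^2=\int\Big(|\beta|^2-\sum(\kappa_2+\kappa_3)\omega_1^2\Big),\qquad
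\int S_{ij}\nabla_i\omega_j=\int\sum(\kappa_2-\kappa_3)k_{23}\omega_1 .$$
Since $S_{ij}\nabla_j\omega_i=S_{ij}\nabla_i\omega_j-|\beta|^2$, equation (3.1) becomes
$$0=\int|S+(\nabla\omega)^t|^2+\int\sum\kappa_1(k_{22}-k_{33})^2+\int\sum\big[\kappa_1(-2k_{23})^2+\kappa_2(k_{23}-\omega_1)^2+\kappa_3(k_{23}+\omega_1)^2\big].$$

The second integrand, and each bracket in the third, has the form $\sum\kappa_iy_i^2$ with $\sum y_i=0$. On that plane this form is positive definite, because $\kappa_1+\kappa_3>0$ and
$$(\kappa_1+\kappa_3)(\kappa_2+\kappa_3)-\kappa_3^2=H/4>0.$$
Hence $k=fg$ and $\omega=0$. Finally $0=\beta=-2df$. ∎

## 4. Noncollapsed limits are smooth

A *solution* will mean an admissible metric $g$ on $M$ with $\operatorname{Ric}g\in\mathcal T$. Rescalings of solutions are solutions. A *limit* is a pointed Gromov–Hausdorff limit $X$ of solutions $(M,g_j,x_j)$ with $\inf_j\operatorname{vol}B(x_j,1)>0$. We pass to subsequences freely, and assume $\operatorname{Ric}g_j\to T\in\mathcal T$.

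We use the following results of Colding and Cheeger–Colding [CC]: volumes of balls converge, and tangent cones of $X$ are metric cones with connected cross-section. By a diagonal argument, tangent cones of limits are limits. Put
$$\theta(x)=\lim_{r\to0}r^{-3}\operatorname{vol}B(x,r).$$
Call $x$ *regular* if $\theta(x)=4\pi/3$, and *singular* otherwise.

**Theorem 4.1.** *No limit has a singular point.*

### 4.1. The regular set

For a solution, let $s(x)=\sup\{r:R\le r^{-2}\text{ on }B(x,r)\}$. Where $s$ is bounded below, both $|\mathrm{Rm}|$ and $|du|$ are bounded, with $u=\mathrm{id}$. A lower volume bound then gives harmonic coordinates with $C^{1,\alpha}$ control. Alternating Schauder estimates for the harmonic map equation and for $\operatorname{Ric}g=u^*T$ bounds all derivatives of $g$ and $u$.

We use the usual point selection. Suppose $Z_j$ is closed, $x_j\in Z_j$ and $s(x_j)\to0$. Then there are $y_j\in Z_j$ and $L_j\to\infty$ with $d(x_j,y_j)\to0$, $L_js(y_j)\to0$, and
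$$s\ge s(y_j)/2\quad\text{on }Z_j\cap B(y_j,L_js(y_j)).\tag{4.1}$$

Anderson's argument [A] gives $\varepsilon>0$ such that
$$\operatorname{vol}B(x,r)\ge(1-\varepsilon)\tfrac{4\pi}3r^3\quad\Longrightarrow\quad s(x)\ge\varepsilon r.\tag{4.2}$$
Indeed, otherwise scale to $r=1$, apply (4.1) with $Z_j=M$, and rescale so that $s(y_j)=1$. The limit is smooth and complete, with $\operatorname{Ric}\ge0$ and Euclidean volume ratios. It is therefore flat. Yet it has a point where $R=1$.

It follows that the regular set $X_{\rm reg}$ of a limit is open and the convergence is smooth there. If $x_j\to x$, then $x$ is singular exactly when $s(x_j)\to0$. The embeddings into $M$ that realize the convergence converge to a harmonic map
$$u:X_{\rm reg}\to(M,T),\qquad \operatorname{Ric}g=u^*T.$$
The estimates supplied by (4.2) pass to limits.

The function $\mu$ extends continuously, by zero, to $H=0$. The inequality
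$$\int R\chi^2\le C\int(|\nabla\chi|^2+\mu\chi^2)\tag{4.3}$$
passes to $X_{\rm reg}$. On each component of $X_{\rm reg}$,
$$\text{either }\mu>0\text{ everywhere, or }\operatorname{Ric}\text{ has eigenvalues }(0,\lambda,\lambda)\text{ everywhere}.\tag{4.4}$$
To see this, apply the weak Harnack inequality to (2.7) on the approximating solutions. It shows that $\{\mu=0\}$ is open and closed. On that set $H_j\to0$ locally uniformly, while (2.8) bounds $P_j$ locally in $L^1$. Thus $\det\operatorname{Ric}g_j=P_jH_j\to0$ locally in $L^1$. Finally, $\lambda_1=0$ and $H=0$ imply $\lambda_2=\lambda_3$.

### 4.2. Singular points are isolated

A harmonic function $f$ on a ball of radius $r$ is *$\varepsilon$-splitting* if $|\nabla f|\le1+\varepsilon$ and the averages of $(|\nabla f|^2-1)^2$ and $r^2|\nabla^2f|^2$ are less than $\varepsilon^2$. By Cheeger–Colding theory, the coordinate of a Euclidean factor of a limit is approximated by $o(1)$-splitting functions. Conversely, functions that are $o(1)$-splitting on every fixed ball converge to such a coordinate.

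We need the three-dimensional case of the following theorem.

**Slicing theorem** (Cheeger–Naber [CN]). *For every $\varepsilon>0$ there is $\varepsilon'>0$ with the following property. Let $\operatorname{Ric}\ge0$, and let $f$ be $\varepsilon'$-splitting on $B(x,2)$ with $f(x)=0$. For all $t\in(-1,1)$ outside a set of measure less than $\varepsilon$, all $y\in f^{-1}(t)\cap B(x,1)$ and all $r\le1$, a positive multiple of $f$ is $\varepsilon$-splitting on $B(y,r)$.*

**Lemma 4.2.** *A limit that splits off a line has no singular point.*

*Proof.* We follow the blow-up scheme of [CN]. Suppose $x$ is singular. Take splitting functions $f_j$ converging to the Euclidean coordinate vanishing at $x$. Choose levels $t_j\to0$ as in the slicing theorem, with $\varepsilon_j\to0$.

By the intermediate value theorem, $Z_j=f_j^{-1}(t_j)$ contains points converging to $x$, and $s\to0$ at these points. Choose $y_j\in Z_j$ as in (4.1), and rescale so that $s(y_j)=1$.

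The new limit splits as $\mathbb R\times S$, and every point of $\{0\}\times S$ is a limit of points of $Z_j$. By (4.1) these points are regular. So the whole limit is smooth. It is not flat, because $s(y_j)=1$.

On this product $\mu=0$ by (2.3). Using long cutoffs in the $\mathbb R$ direction in (4.3) gives $\int_SR\chi^2\le C\int_S|\nabla\chi|^2$. The complete surface $S$ has nonnegative curvature, hence at most quadratic area growth. Logarithmic cutoffs now give $R\equiv0$, a contradiction. ∎

Let $p$ be a singular point of a limit $X$, and let $C(Y)$ be a tangent cone at $p$. Tangent cones of $C(Y)$ away from its vertex split off a line. By Lemma 4.2, $C(Y)$ is therefore smooth away from its vertex. Write its metric as $dr^2+r^2h$, so that
$$\operatorname{Ric}=(K_h-1)h.$$
Since $Y\times(1,2)$ embeds in $M$, the surface $Y$ is orientable. Thus $Y$ is a sphere with $K_h\ge1$. Also $K_h\not\equiv1$, since $p$ is singular.

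Apply (4.3) on the cone with a fixed radial cutoff. As $\mu=0$, Gauss–Bonnet gives $4\pi-|Y|\le C|Y|$. Hence
$$\theta(p)=|Y|/3\ge\theta_0>0,\tag{4.5}$$
with $\theta_0$ depending only on $\mathcal T$.

We claim that $K_h>1$ everywhere. The map $u$ on the cone is independent of $r$, and restricts to a nonconstant weakly conformal harmonic map of $Y$. A zero of $K_h-1$ would be a branch point. In suitable coordinates there,
$$u(z)=(z^m,0)+o(|z|^m)\in\mathbb C\times\mathbb R,\qquad m\ge2,$$
with the corresponding expansion of $du$ [GOR]. So some simple closed curve around the branch point projects under $u$ to an $m$-fold covering of a circle in $\mathbb C$. The existence of such a curve persists under $C^1$-small perturbations, and $u|_Y$ is a $C^1$ limit of embeddings. We would obtain an embedded circle in $S^1\times\mathbb R$ that covers $S^1$ with degree $m$. This is impossible, because the sheets are ordered by height. The claim follows.

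By (4.2), rescalings of $X$ converge to its tangent cones at $p$ smoothly away from the vertex. Thus singular points are isolated. Since the cross-sections are connected, $X_{\rm reg}$ is connected.

Near $p$ the smallest Ricci eigenvalue is simple. Let $\nu$ be its unit eigenfield, oriented so that $\operatorname{div}\nu>0$, and put
$$\rho=2/\operatorname{div}\nu .$$
On each tangent cone, $\nu=\partial_r$ and $\rho=r$. Therefore, as $x\to p$,
$$\begin{gathered}
\rho/d(p,x)\to1,\qquad \nabla\rho-\nu\to0,\qquad \rho^2\Delta\log\rho\to1,\qquad \rho\,\nabla\nu|_{\nu^\perp}\to\mathrm{Id},\\
\rho^2\nabla_\nu du+\rho\,du\to0,\qquad \rho^2\mu\to0,\qquad \liminf\rho^2R>0 .
\end{gathered}\tag{4.6}$$
In particular $R\to\infty$ at every singular point. For small $\varepsilon$, let $\Omega_\varepsilon$ be the punctured neighbourhood $\{\rho<\varepsilon\}$ of $p$.

### 4.3. A singular point forces Euclidean volume growth

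**Lemma 4.3.** *If $p\in X$ is singular, then $\operatorname{vol}B(p,r)\ge\theta_0r^3$ for every $r>0$.*

*Proof.* We first exclude the alternative $\mu>0$ in (4.4). In that case §2 applies on $X_{\rm reg}$, and we take $\nu$ as the first frame vector. As $x\to p$, we have $a_1/N\to1$, and (4.6) gives $\rho\nabla_\nu\log N\to-1$. Lemma 2.1 therefore gives, for each fixed $\vartheta\in(0,1)$,
$$Q\ge(1-\vartheta)(2-o(1))\rho^{-2}+\vartheta\gamma|\nabla F|^2 .$$
Put $y=\log(\mu\rho^2)$. By (2.6) and (4.6), there is $c>0$, independent of $\vartheta$, such that
$$\Delta y\le-\tfrac12\vartheta\gamma|\nabla y|^2+\big(2\vartheta+4\vartheta\gamma-c+o(1)\big)\rho^{-2}.$$
For small $\vartheta$, the positive function $e^{\vartheta\gamma y/2}$ is thus superharmonic near $p$. So is $\rho^{-1/2}$, by (4.6). Apply the minimum principle to $e^{\vartheta\gamma y/2}+t\rho^{-1/2}$ and let $t\downarrow0$. This gives $\liminf_{x\to p}\mu\rho^2>0$, contradicting (4.6).

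Hence $\operatorname{Ric}=\lambda(g-\nu\otimes\nu)$ wherever it is nonzero, with $\nu$ now denoting a unit vector in its kernel. The Bianchi identity and the formula for the curvature tensor in dimension three give
$$\nabla_\nu\nu=0,\qquad \nu(\lambda)=-\lambda\operatorname{div}\nu,\qquad \mathrm{Rm}(\cdot,\nu)\nu=0 .$$
So $A=\nabla\nu|_{\nu^\perp}$ satisfies $\nabla_\nu A+A^2=0$.

By (4.6), an integral curve of $\nu$ through $\Omega_\varepsilon$ reaches $p$ in finite backward time, and $A^{-1}\to0$ there. If $t$ denotes arclength from $p$, it follows that
$$A=\mathrm{Id}/t,\qquad \rho=t,\qquad \lambda=\mathrm{const}/t^2\tag{4.7}$$
along the curve.

The definitions of $\nu$ and $\rho$ extend to the open set $\mathcal U\subset X_{\rm reg}$ where $\lambda>0$ and $\operatorname{div}\nu\ne0$. Equations (4.7) hold as long as the curve stays in $\mathcal U$. Going forward, $R$ stays bounded, so the curve cannot reach a singular point. By (4.7) it stays in $\mathcal U$ for all time.

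The flow of the smooth field $\rho\nu$ is therefore defined on $\Omega_\varepsilon$ for all positive times. It is injective, and $\operatorname{div}(\rho\nu)=3$ along these orbits. At time $\log(r/\varepsilon)$ it maps $\Omega_\varepsilon$ into $B(p,r)$. Hence
$$\operatorname{vol}B(p,r)\ge(r/\varepsilon)^3\operatorname{vol}\Omega_\varepsilon\longrightarrow\theta(p)r^3\qquad(\varepsilon\to0).$$
Now use (4.5). ∎

*Proof of Theorem 4.1.* Suppose $x_j\to p$ with $p$ singular. Fix $\kappa>0$ smaller than both $\theta_0$ and $\inf_j\operatorname{vol}B(x_j,1)$. Since $M$ is compact, there are $r_j\ge1$ with $\operatorname{vol}B(x_j,r_j)=\kappa r_j^3$.

The base point of the limit of $(M,r_j^{-2}g_j,x_j)$ is singular, since $s(x_j)/r_j\to0$. Its unit ball has volume $\kappa<\theta_0$. This contradicts Lemma 4.3. ∎

## 5. Compactness

**Theorem 5.1.** *The set of solutions of volume one is compact in the smooth topology.*

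We use standard consequences of $\operatorname{Ric}\ge0$ (see [L]): volume and Laplacian comparison, the Poincaré and mean value inequalities on balls, the Cheng–Yau gradient estimate, and the Li–Yau heat kernel estimates.

Let $g$ be a solution and $T=\operatorname{Ric}g$. For Lipschitz $\chi:M\to[0,1]$, the $L^1$ Sobolev inequality of $T$ gives
$$\min\big(\operatorname{vol}_T\{\chi=0\},\operatorname{vol}_T\{\chi=1\}\big)^{2/3}\le C\int|d\chi|_T\,dv_T\le C\int R\,|d\chi|_g\,dv_g .\tag{5.1}$$
Also, by (2.3),
$$\mu^{3/2}dv_g\le dv_T.\tag{5.2}$$

### 5.1. Choice of scale

Let $g_j$ be solutions and $T_j=\operatorname{Ric}g_j$. Every ball of radius $2$ is covered by a universal number $N_0$ of unit balls. Scale $g_j$ and choose $x_j$ so that
$$\operatorname{vol}_{T_j}B_{g_j}(x_j,1)=\max_x\operatorname{vol}_{T_j}B_{g_j}(x,1)=\frac{\operatorname{vol}_{T_j}M}{2N_0}.$$
Then $B(x_j,2)$ carries at most half of the $T_j$-volume. By (5.1), (2.8), (5.2) and Hölder's inequality,
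$$c\le\int_{B(x_j,2)}R\le C\operatorname{vol}B(x_j,3)+C\operatorname{vol}B(x_j,3)^{1/3}.$$
So the sequence does not collapse. By Theorem 4.1 it converges smoothly to a complete manifold $(X,g,o)$, with a map $u:X\to(M,T)$.

By our normalization, the Jacobian of $u$ is not identically zero. Thus $\mu>0$ by (4.4). So $g$ is admissible and $u$ is a local diffeomorphism. Being also a limit of embeddings, $u$ is injective.

If $X$ is compact, then $u$ is a diffeomorphism and $g_j\to(u^{-1})^*g$ smoothly, which proves the theorem. **Assume from now on that $X$ is noncompact.**

### 5.2. Decay at infinity

Write $d=d(o,\cdot)$, $B_r=B(o,r)$, $A_r=B_{2r}\setminus B_r$, $V(r)=\operatorname{vol}B_r$ and $v(r)=V(r)/r^3$.

First, $v(r)\to0$ as $r\to\infty$. Otherwise, for $r_j\to\infty$ sufficiently slowly, $(M,r_j^{-2}g_j,x_j)$ would be noncollapsed. Its limit would have a singular base point because $R(o)>0$, contradicting Theorem 4.1.

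Let $m(r)=\operatorname{vol}_Tu(X\setminus B_r)$. For $r\ge1$, inequalities (5.1), (2.8) and (5.2) give
$$m(2r)^{2/3}\le\frac Cr\int_{A_r}R\le Cv(r)+Cv(r)^{1/3}m(r/2)^{2/3}.$$
By volume doubling, the function $q=m^{2/3}/v$ satisfies $q(2r)\le C+Cv(r)^{1/3}q(r/2)$. Since $v\to0$, it is bounded for large $r$. Using (5.2) and (2.8) once more, we obtain
$$\int_{A_r}\mu\le Cv(r)^{1/3}\,\frac{V(r)}{r^2},\qquad \int_{A_r}(R+|\nabla F|^2)\le C\,\frac{V(r)}{r^2}.\tag{5.3}$$

Given any sequence $r_j\to\infty$, rescale $X$ by $r_j^{-1}$. Put $v_j=v(r_j)\to0$, and let $\mathfrak m_j$ be the rescaled volume measure divided by $v_j$. Then $\mathfrak m_j(B_1)=1$. On each fixed annulus about $o$ in the rescaled metrics,
$$\int(R+|\nabla F|^2)\,d\mathfrak m_j\le C,\qquad\int\mu\,d\mathfrak m_j\to0.\tag{5.4}$$
After passing to a subsequence, $\mathfrak m_j(B_t)\to\bar V(t)$ locally uniformly for $t>0$.

**Lemma 5.2.** $\displaystyle\int_1^\infty\frac{t\,dt}{\bar V(t)}=\infty$.

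The proof separates spherical level sets from those of higher genus, an idea used by Huisken–Koerber [HK] and, for harmonic functions, in [BMOP].

*Proof.* Suppose the integral is finite. Choose $L_j\to\infty$ so slowly that
$$\int_1^{2L_j}\big|t/\mathfrak m_j(B_t)-t/\bar V(t)\big|\,dt\to0.$$
Let $G_j$ be $v_j$ times the Dirichlet Green function of $B_{L_j}$ with pole $o$. The standard Green function estimates give
$$G_j\ge c_1>0\ \text{ on }B_1,\qquad G_j\le C\int_d^{2L_j}\frac{t\,dt}{\mathfrak m_j(B_t)} .$$
So for each compact interval $I\subset(0,c_1)$ and large $j$, the set $G_j^{-1}(I)$ lies in a fixed annulus $\{1\le d\le L\}$. There $|\nabla G_j|\le CG_j$, with $C$ independent of $I$.

Let $\Sigma_t=\{G_j=t\}$ be a regular level, with unit normal $n$, second fundamental form $\mathrm{II}$ and mean curvature $\mathsf h$. Its flux is $\int_{\Sigma_t}|\nabla G_j|=v_j$. Define
$$w_j(t)=v_j^{-1}\int_{\Sigma_t}|\nabla G_j|^2\le Ct .$$
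The coarea formula and Hölder's inequality give
$$|I|=\int_{G_j^{-1}(I)}|\nabla G_j|^2d\mathfrak m_j\le\Big(\int_Iw_j\Big)^{2/3}\mathfrak m_j(B_L)^{1/3}.\tag{5.5}$$

By Bochner's formula, $|\nabla G_j|$ is subharmonic away from $o$. Where it is nonzero,
$$\Delta|\nabla G_j|\ge|\nabla G_j|\big(|\mathrm{II}|^2+\operatorname{Ric}(n,n)\big).$$
Testing against nonnegative functions of $G_j$ yields, in the sense of distributions,
$$w_j''\ge v_j^{-1}\int_{\Sigma_t}\big(|\mathrm{II}|^2+\operatorname{Ric}(n,n)\big).\tag{5.6}$$
The divergence theorem gives $|w_j'|=v_j^{-1}\big|\int_{\Sigma_t}\mathsf h|\nabla G_j|\big|$ almost everywhere. Hence
$$(w_j')^2\le w_j\,v_j^{-1}\int_{\Sigma_t}\mathsf h^2.\tag{5.7}$$

The $w_j$ are convex and locally uniformly bounded, so the masses $w_j''(I)$ are bounded. By (5.4) and (5.6),
$$\int_I\int_{\Sigma_t}(R+\mathsf h^2)\,dt\le C_Iv_j\to0 .$$
The Gauss equation is $2K_\Sigma=R-2\operatorname{Ric}(n,n)+\mathsf h^2-|\mathrm{II}|^2$. A spherical component therefore has $\int(R+\mathsf h^2)\ge8\pi$. So the set of $t\in I$ for which $\Sigma_t$ has a spherical component has measure tending to zero.

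For all other regular levels, $\int K_\Sigma\le0$, since $X$ is orientable. As $\operatorname{Ric}(n,n)\le R$, this gives
$$\int_{\Sigma_t}\mathsf h^2\le\int_{\Sigma_t}\big(|\mathrm{II}|^2+\operatorname{Ric}(n,n)\big).$$
By (5.6) and (5.7), $w_j''\ge(w_j')^2/w_j$ outside a subset of $I$ of measure $o(1)$.

A subsequence of $w_j$ converges to a convex function $w$ on $(0,c_1)$, and the derivatives converge almost everywhere. Since $0\le w\le Ct$, the function $w$ is nondecreasing. It is then positive by (5.5). Fatou's lemma gives $w''\ge(w')^2/w$, so $\log w$ is convex. But $\log w\to-\infty$ as $t\downarrow0$, which is impossible for a finite convex function. ∎

### 5.3. The contradiction

In the original metric of $X$, let $\alpha(r)$ be the minimum, over points $x$ with $d(x)=r$, of the average of $F$ on $B(x,r/2)$. By (5.3) and Jensen's inequality,
$$\alpha(r)\le C-2\log r.\tag{5.8}$$
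By (5.3) and the Poincaré inequality, the mean oscillation of $F$ on all these balls is bounded by one constant $C_1$ for large $r$.

**Lemma 5.3.** *There is $\Lambda$ such that, for every $L\ge2$,*
$$\liminf_{r\to\infty}\big(\alpha(Lr)-\alpha(r)\big)\ge-\Lambda .$$

*Proof.* Take any $r_j\to\infty$. With $\Lambda_0$ to be chosen and $F$ computed in the original metric, put
$$f_j=F-\alpha(r_j),\qquad \zeta_j=\big(1-e^{\gamma(f_j+\Lambda_0)}\big)_+ .$$
Now work in the rescaled metrics. We have $0\le\zeta_j\le1$, and $\Delta\zeta_j\ge-C\mu$ weakly by (2.7).

*Step 1: the inner annulus.* Let $B=B(x,\frac12)$ with $d(x)=1$. The average of $f_j$ on $B$ is nonnegative, so the average of $\zeta_j$ is at most $C_1/\Lambda_0$.

Solve $-\Delta h_j=C\mu$ on $B$ with zero boundary values. Then $h_j\ge0$ and
$$\int_Bh_j\,d\mathfrak m_j\le C\int_B\mu\,d\mathfrak m_j\to0.$$
Here we used duality with the Dirichlet solution of $-\Delta E=1$ on $B$. That solution is uniformly bounded, since $\Delta d^{-2}\ge2d^{-4}$.

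The function $(\zeta_j-h_j)_+$ is subharmonic and at most $\zeta_j$. By the mean value inequality, $\zeta_j\le h_j+C/\Lambda_0$ on $B(x,\frac14)$. Fix $\Lambda_0$ with $C/\Lambda_0\le\frac12$. This choice is independent of $L$ and of the sequence.

Put $\psi_j=(\zeta_j-\frac12)_+$. Covering by boundedly many such balls gives
$$\int_{\{1\le d\le9/8\}}\psi_j\,d\mathfrak m_j\to0.\tag{5.9}$$

*Step 2: propagation outward.* Since $0\le\psi_j\le1$ and $\Delta\psi_j\ge-C\mu$,
$$\int|\nabla\psi_j|^2\chi^2d\mathfrak m_j\le4\int\psi_j^2|\nabla\chi|^2d\mathfrak m_j+C\int\mu\chi^2d\mathfrak m_j .$$
Take $\chi$ radial and compactly supported, zero on $B_1$, and equal to one on $\{17/16\le d\le2L\}$.

Lemma 5.2 gives $\sum_k4^k/\bar V(2^k)=\infty$. Let $\chi$ decrease to zero over many intervals $[2^k,2^{k+1}]$, linearly on each, with drops proportional to $4^k/\bar V(2^k)$. In this way the upper limit of the energy of its outer part can be made arbitrarily small. By (5.4) and (5.9),
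$$\int_{\{17/16\le d\le2L\}}|\nabla\psi_j|^2d\mathfrak m_j\to0 .$$
Apply the Poincaré inequality along chains of small balls centred on minimizing geodesics from $o$. Together with (5.9), this gives
$$\int_{\{1\le d\le3L/2\}}\psi_j\,d\mathfrak m_j\to0.$$

Consequently, for large $j$ and every $x$ with $d(x)=L$, we have $\zeta_j\le\frac34$ on at least half of $B(x,L/2)$. On that subset $f_j\ge-\Lambda_0-\gamma^{-1}\log4$. The average of $f_j$ on the ball is therefore at least
$$-\Lambda:=-\Lambda_0-\gamma^{-1}\log4-2C_1.\qquad∎$$

Choose $L\geq2$ with $2\log L>\Lambda+1$. For a sufficiently large $r$, Lemma 5.3 gives $\alpha(L^kr)\ge\alpha(r)-k(\Lambda+1)$ for all $k$. This contradicts (5.8). Hence $X$ is compact, and Theorem 5.1 is proved. ∎

## 6. Proofs of the main results

### Proof of Theorem A

*Compactness.* Suppose $g$ is admissible and $\operatorname{Ric}g=cT$. Use the target metric $cT$, and evaluate (2.5) at a minimum of $H$ and (2.2) at a maximum of $R$. This gives
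$$\tfrac13\min R_T\le c\le2\max\sec_T.\tag{6.1}$$
By Theorem 5.1, the admissible pairs $(g,c)$ with $\operatorname{vol}g=1$ form a compact set when $T$ ranges over a compact set of metrics of positive Ricci curvature.

*Constant curvature.* If $T$ has constant curvature $K>0$, then (6.1) gives $c=2K$. So $cT$ has curvature $\frac12$, and (2.2) becomes
$$\tfrac12\Delta R=|B|^2+\tfrac32\big|\operatorname{Ric}-\tfrac R3g\big|^2.$$
Hence $g$ is Einstein, and is a constant multiple of $T$. Thus there is exactly one normalized admissible pair.

*Local solvability and uniqueness.* We use DeTurck's trick. Put
$$W^k=g^{ij}\big(\Gamma(g)-\Gamma(T)\big)^k_{ij},\qquad \Phi(g,c,T)=\operatorname{Ric}g-cT-\tfrac12\mathcal L_Wg .$$
The operator $\Phi$ is elliptic in $g$, with principal part $-\frac12g^{ij}\partial_i\partial_j$. The tension field of the identity map is $-W$, so (2.1) gives
$$2\mathcal B_g\Phi=(-\Delta+2cT-\operatorname{Ric}g)W.\tag{6.2}$$
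Every solution of (1.1) has $W=0$, hence $\Phi=0$. Near such a solution, $2cT-\operatorname{Ric}g>0$. There (6.2) shows conversely that $\Phi=0$ implies $W=0$, and hence (1.1).

Consider the derivative of $(\Phi,\operatorname{vol}g)$ with respect to $(g,c)$ at an admissible solution. As a map $C^{3,\alpha}\times\mathbb R\to C^{1,\alpha}\times\mathbb R$, it is Fredholm of index zero.

Let $(k,\dot c)$ lie in its kernel. Differentiating (6.2) gives $\dot W=0$, so $\operatorname{Ric}'(k)=\dot cT$. The trace of the left side is a divergence, so $\dot c=0$. Proposition 3.1 and the volume constraint then give $k=0$.

The derivative is therefore invertible. By the implicit function theorem and elliptic regularity, the normalized admissible pairs locally form a continuous graph over $T$.

*Continuation.* By [H1], the normalized Ricci flow joins $T$ to a metric of constant curvature through metrics of positive Ricci curvature. After reparametrization this is a path on $[0,1]$, continuous in the smooth topology.

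The normalized admissible pairs over this path form a compact space whose projection to $[0,1]$ is a local homeomorphism. So the number of pairs is constant along the path. It equals one at the constant curvature end, and hence equals one at $T$.

Continuous dependence follows from compactness and uniqueness. Invariance under isometries follows from uniqueness. ∎

### Proof of Corollary B

Put $h_0=T$. Admissible metrics have positive Ricci curvature, so Theorem A can be applied repeatedly. It gives unique admissible metrics $h_{i+1}$ of volume one and constants $c_i>0$ with $\operatorname{Ric}h_{i+1}=c_ih_i$. The required sequence is $g_i=c_ih_i$, and uniqueness at each step shows that there is no other. ∎

### Proof of Proposition C

Take $T=dt^2+f(t)^2g_{S^2}$ on $S^3$ with $f\le1$. Arrange that $f=1$ on two intervals of length $2$, and that $f(t_*)=\frac12$ at a point between them. With standard caps and a slowly varying neck, $T$ has positive scalar curvature.

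Suppose $g$ is admissible and $\operatorname{Ric}g=cT$. For each Killing field $Z$ of $T$, we have $\operatorname{Ric}'(\mathcal L_Zg)=0$. By Proposition 3.1, $\mathcal L_Zg$ is a constant multiple of $g$. The constant is zero because the volume is preserved. Hence $g$ is $\mathrm{SO}(3)$-invariant, say $g=dr^2+h(r)^2g_{S^2}$.

With $p=h'$, the equation reads
$$-\frac{2h''}{h}\,dr^2=c\,dt^2,\qquad 1-p^2-hh''=cf^2 .$$
So $p$ decreases strictly from $1$ to $-1$, and away from the poles
$$\Big(\frac{dp}{dt}\Big)^2=\frac c2\,(cf^2+p^2-1)>0 .$$
At the zero of $p$ this gives $c>1$. At $t_*$ it gives $p^2>1-c/4$.

On at least one of the two cylindrical intervals, $p$ has constant sign and $|p|\ge|p(t_*)|$. There $(dp/dt)^2>3c^2/8>3/8$. So $p$ changes by more than $1$ on that interval without changing sign. This contradicts $|p|\le1$. ∎
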